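\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Sharp mobility edges in one-dimensional quasiperiodic chains with power-law hopping or finitely smooth potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Aubry-Andr\'e transition survives as a sharp mobility edge when either the hopping or the potential acquires small additional terms that decay only as a sufficiently high power. For every frequency of bounded type, a continuously differentiable curve separates purely absolutely continuous spectrum from pure point spectrum, with no undecided window between them. The result covers hopping $1/l^\gamma$ with large $\gamma$, for which the edge is unique. We also compute the curve with a controlled remainder. It confirms the ansatz of Vu and Das Sarma at first order in the second harmonic, and corrects it by a frequency-dependent term at first order in the third.
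\end{abstract}
\maketitle

\section{Introduction}

A mobility edge is an energy at which the eigenstates of a quantum particle change from extended to localized. Uncorrelated disorder \cite{Anderson} does not produce one in a short-range chain, because it localizes every state. Quasiperiodic modulation can do so.

The reference case is the Aubry-Andr\'e (AA) model \cite{AA}. Its self-duality fixes the transition at potential strength $V=2$ for all energies \cite{J99}. The two simplest ways to break this duality are
\begin{align}
(H^{\rm pot}_\theta\psi)_n&=\psi_{n+1}+\psi_{n-1}+V\sum_{l\ge1}t_l\cos[2\pi l(\theta+n\beta)]\,\psi_n,\label{pot}\\
(H^{\rm hop}_\theta\psi)_n&=\sum_{l\ge1}t_l(\psi_{n+l}+\psi_{n-l})+V\cos[2\pi(\theta+n\beta)]\,\psi_n,\label{hop}
\end{align}
with real $t_l$, $t_1=1$ and irrational $\beta$. The AA model has $t_l=0$ for $l\ge2$.

Exact mobility edges are known for geometric $t_l$, in the Biddle-Das Sarma (BD) and Ganeshan-Pixley-Das Sarma (GPD) models \cite{BD,GPD,WXYZZ}. For other coefficients, Gon\c{c}alves \emph{et al.} locate the edge through hidden dualities of commensurate approximants \cite{Goncalves}. Vu and Das Sarma \cite{VD} reduced this idea to a closed-form ansatz and applied it to both models, including $t_l=l^{-\gamma}$. Their ansatz is independent of $\beta$ and has no error bound. Power-law chains have also been studied numerically \cite{Gopal,Deng}.

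Rigorous theory falls into two groups. For analytic coefficients, Avila's global theory \cite{Avila} describes the transition by making the phase $\theta$ complex. Much is now known near the AA model \cite{GJY,HS} and for exponentially decaying hopping \cite{LWYZ}. For power-law hopping or finitely smooth potentials the phase cannot be made complex, and the available theorems require very large or very small coupling \cite{Sinai,FSW,CaiGe,ShiWen}. To our knowledge, none of them reaches the transition.

In this work we determine the spectral type on both sides of the transition, arbitrarily close to it, when $t_l$ decays as a high power. The mechanism is a competition between two power laws. A harmonic of order $l$ acts at length scale $l$, and we show that the critical chain amplifies it by at most a fixed power of $l$. Harmonics that decay faster can therefore be absorbed, scale by scale, into an analytic model.

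The proof draws on several earlier ideas. We use the renormalization of Avila and Krikorian \cite{AK} and the analytic smoothing method of Moser and Zehnder \cite{Zehnder}. The reduction of a renormalized equation to trigonometric polynomials follows the monodromization idea of Buslaev and Fedotov \cite{BF}. We also use fractional moments \cite{AM} and Jitomirskaya's interpolation argument \cite{J99}.

\section{Analytic reduction and mobility edge formula}\label{sec2}

Let $\beta\in(0,1)$ be irrational, with all continued-fraction digits at most $M$. The golden mean has $M=1$. For an exponent $s$, put
\[
\varepsilon=\sum_{l\ge2}l^s|t_l|,\qquad \varepsilon'=\sum_{l\ge4}l^s|t_l|.
\]

\begin{theorem}
There are $s$ and $\varepsilon_0>0$, depending only on $M$, with the following property. If $\varepsilon\le\varepsilon_0$, each of the models \eqref{pot} and \eqref{hop} has a $C^1$ function $V_c(E)$, $|E|\le7$, such that for every $V\in[1,4]$ and almost every $\theta$:

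(i) The spectrum is purely absolutely continuous in $\{E:V<V_c(E)\}$.

(ii) The spectrum is pure point in $\{E:V>V_c(E)\}$. The eigenfunctions decay exponentially for $H^{\rm pot}$ and are $O(|n|^{-2})$ for $H^{\rm hop}$. For $H^{\rm pot}$, the Lyapunov exponent on this part of the spectrum is $[1+O(\varepsilon)]\ln[V/V_c(E)]$.

(iii) With the upper sign for $H^{\rm hop}$ and the lower sign for $H^{\rm pot}$,
\begin{equation}\label{ME}
V_c(E)=2\pm2\left[t_2E+t_3\left(E^2-1+2\cos2\pi\beta\right)\right]+O(t_2^2+t_3^2+\varepsilon').
\end{equation}
The same error bound holds for $dV_c/dE$.
\end{theorem}

The interval $|E|\le7$ contains the whole spectrum.

\subsection{Transfer matrices}

We treat both models through one transfer matrix,
\begin{equation}\label{S}
S[w]=\begin{pmatrix}w&-1\\1&0\end{pmatrix},\qquad w_p(\theta)=e-2\lambda\sum_{l\ge1}t_l\cos2\pi l\theta .
\end{equation}
For $H^{\rm pot}$ the parameter is $p=(e,\lambda)=(E,V/2)$. For $H^{\rm hop}$ we use its Aubry dual, the nearest-neighbor chain with $p=(2E/V,2/V)$, which has the same spectrum and density of states. We let $p$ range over $|e|\le15$, $1/3\le\lambda\le3$.

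A cocycle is a $1$-periodic $SL(2,\mathbb C)$-valued function $A$ of $\theta=x+iy$. Its iterates are $A_n(\theta)=A(\theta+(n-1)\beta)\cdots A(\theta)$, and $L(A,y)$ is its Lyapunov exponent on the line $\operatorname{Im}\theta=y$. A function is called real if it is real for real $\theta$. Conjugation by $B$ means $A\mapsto B(\cdot+\beta)^{-1}AB$. We write $\|\cdot\|_h$ for the supremum norm on $|y|<h$.

For $S[w]$, the integrated density of states $N$ is continuous and equals $1-2\rho$, where $\rho$ is the rotation number. An energy is outside the spectrum exactly when $S[w]$ is uniformly hyperbolic \cite{Johnson}. We call a number $u$ \emph{nonresonant} if $\operatorname{dist}(2u-m\beta,\mathbb Z)\ge c(1+|m|)^{-2}$ for some $c>0$ and all $m\in\mathbb Z$. Almost every $u$ is nonresonant.

We use the following known results. All frequencies in them have digits at most $M$.

(F1) For holomorphic $A$, $L(A,y)$ is convex and piecewise linear in $y$, with slopes in $2\pi\mathbb Z$. It is jointly continuous in $A$ and the frequency. A line is uniformly hyperbolic if and only if $L$ is positive and affine near it. There the invariant directions are holomorphic and $L$ is pluriharmonic in $A$ \cite{Avila,BJ}.

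(F2) A real analytic cocycle with $L(A,y)=0$ for all small $y$ has real analytic $PSL(2,\mathbb R)$ conjugates that converge to a constant on a fixed strip \cite{ARC}.

(F3) For analytic $A$ and each $\mu>0$, the set where $|\ln\|A_n\|-nL|>\mu n$ has measure at most $Ce^{-cn}$ \cite{GS}. By the continuity in (F1), the constants are uniform on compact sets of cocycles and frequencies. Also, $\|A_n\|\le Ce^{n(L+\mu)}$ everywhere on the line \cite{Furman}.

(F4) Fix a sufficiently large integer $k\ge80$. Suppose a real cocycle is $C^k$-close to a constant and its rotation number is nonresonant. Then it is conjugate to a constant by a map of class $C^{[k/20]}$. The required closeness depends only on $M$, $k$ and the norm of the constant \cite{CaiGe}.

Set $R=10(M+2)^2$. Let $\mathcal A$ be the set of real holomorphic cocycles on $|y|<R$ that lie within $1/10$ of some $S[e-2\lambda\cos2\pi(\theta+x_0)]$, with $p$ in the range above and $x_0$ real.

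For $|y|\ge1$, the upper left entry of $A\in\mathcal A$ exceeds $160$ in modulus, while the others are at most $1.1$. These lines are therefore uniformly hyperbolic, and $L$ has slope $\pm2\pi$ on them. By (F1),
\begin{equation}\label{profile}
L(A,y)=\max\{L_0,\ \Lambda_A+2\pi|y|\},\qquad L_0=\Lambda_A+2\pi y_* ,
\end{equation}
which defines the turning point $y_*=y_*(A)\ge0$. The same entry bounds give $L_0\le4$ and $y_*<1$. The intercept $\Lambda_A$ is analytic and Lipschitz in $A$, since it is determined on the line $y=1$.

We call a line \emph{$K$-hyperbolic} if the projection $P$ onto the stable direction along the unstable one satisfies
\[
\|A_nP\|+\|A_{-n}(1-P)\|\le Ke^{-n/K}\qquad(n\ge0).
\]
The operator $v\mapsto v(\cdot+\beta)-Av$ then has an inverse of norm $O(K^2)$. Hence uniform hyperbolicity survives perturbations of size $cK^{-2}$.

Below, $C$ and $c$ may depend on $M$ and $s$. The exponent $\tau$ may grow from line to line, but \emph{it never depends on $s$}. We choose $s$ large compared with $\tau$, and then $\varepsilon_0$ small. The main estimate is proved in Appendix~\ref{appA}.

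\begin{lemma}\label{hyp}
Let $A\in\mathcal A$, $0<\delta\le1$ and $K=C\delta^{-\tau}$.
(i) If $y_*\le\delta/2$, every line with $\delta\le|y|<R$ is $K$-hyperbolic.
(ii) If $y_*\ge\delta$ and $L_0\ge\pi y_*$, the real line is $K$-hyperbolic.
\end{lemma}

\subsection{Absorbing the high harmonics}

We call $A$ \emph{reversible} if $\sigma_xA(-\theta)^{-1}\sigma_x=A(\theta)$, where $\sigma_x$ is the Pauli matrix. This holds for $S[w]$ with even $w$. For reversible $A$, define
\[
\partial Y=A^{-1}Y(\cdot+\beta)A-Y,\quad
F^\sharp=-A^{-1}\sigma_xF(-\theta)\sigma_xA,\quad
Y^\flat=\sigma_xY(\beta-\theta)\sigma_x .
\]
Direct substitution gives $(\partial Y)^\sharp=\partial(Y^\flat)$. For small $F$, the cocycle $Ae^F$ is reversible exactly when $F^\sharp=F$. Conjugation by $e^Y$ preserves reversibility when $Y^\flat=Y$.

\begin{lemma}\label{lin}
Let $A\in\mathcal A$ be reversible, with $y_*\le\delta/2$ and $\delta\le1$. Let $F=F^\sharp$ be real, traceless and holomorphic on $|y|<4\delta$. Then $F=\partial Y+F'$ with real traceless $Y=Y^\flat$ and $F'=F'^\sharp$, and
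\[
\|Y\|_{2\delta}+\|F'\|_R\le C\delta^{-\tau}\|F\|_{4\delta}.
\]
\end{lemma}

\begin{proof}
On each zone $\delta<\pm y<4\delta$, put $Q=1-2P$ and write
\[
F=(1-P)FP+PF(1-P)+\varphi Q .
\]
The first two terms lie in the range of $\partial$. Indeed, Lemma~\ref{hyp} makes the geometric series in forward and backward iterates converge, with sum $O(K^3\|F\|)$. For scalar $\chi$ we have $\partial(\chi Q)=[\chi(\cdot+\beta)-\chi]Q$. Fourier series then remove $\varphi$ up to its mean, at the cost of a power of $\delta$. Thus
\[
F=\partial Y^\pm+c^\pm Q\qquad\text{on } 3\delta/2\le\pm y\le7\delta/2,
\]
with constants $c^\pm$.

Split the Fourier series as $Y^\pm=Y^\pm_{\rm in}+Y^\pm_{\rm out}$. The first part is holomorphic for $\pm y\le3\delta$, and the second for $\pm y\ge2\delta$. Set $Y=Y^+_{\rm in}+Y^-_{\rm in}$ and $F'=F-\partial Y$. On $2\delta\le\pm y\le3\delta$,
\[
F'=\partial(Y^\pm_{\rm out}-Y^\mp_{\rm in})+c^\pm Q .
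\]
The right side continues $F'$ to $\pm y<R$. Every step costs at most a power of $\delta$. Averaging over complex conjugation and over $(\sharp,\flat)$ gives the symmetries.
\end{proof}

Let $\delta_j=2^{-j}$, and let $w^{(j)}$ be $w_p$ restricted to the harmonics $l<2^{j+2}$. Then
\[
\|w^{(j+1)}-w^{(j)}\|_{4\delta_j}\le C\varepsilon'\delta_j^s .
\]
We construct real $B_j$ and reversible $A^{j}\in\mathcal A$ such that
\begin{equation}\label{ind}
B_j(\cdot+\beta)^{-1}S[w^{(j)}]B_j=A^{j}e^{F_j},\qquad \|F_j\|_{4\delta_j}\le C_1\varepsilon'\delta_j^s .
\end{equation}
We start from $B_0=1$, $A^0=S[w^{(0)}]$ and $F_0=0$. For small $\varepsilon$, $A^0$ is within $1/20$ of the AA cocycle.

If $y_*(A^j)>\delta_j/2$, we stop. Otherwise we apply Lemma~\ref{lin} to $F_j$ and set $B_{j+1}=B_je^Y$ and $A^{j+1}=A^je^{F'}$. The linear terms cancel, so
\[
\|F_{j+1}\|_{4\delta_{j+1}}\le C(\delta_j^{-\tau}\|F_j\|_{4\delta_j})^2+C\varepsilon'\delta_j^s .
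\]
This closes the induction for $s\ge2\tau+1$, large $C_1$ and small $\varepsilon$. The increments of $A^j$ and $B_j$ are $O(\varepsilon'\delta_j^{s-\tau})$, so $A^j$ stays in $\mathcal A$ and $B_j$ stays near $1$. There are three possible outcomes.

\emph{Case 1: the iteration never stops.} Then $B_j$ converges in $C^k$, and $A^j$ converges to a reversible $A^\infty\in\mathcal A$. By continuity, $y_*(A^\infty)=0$. Hence $S[w_p]$ is conjugate to an analytic cocycle, and its Lyapunov exponent is $\Lambda_{A^\infty}\ge0$.

\emph{Case 2: it stops at step $j$ with $L_0(A^j)\ge\pi y_*(A^j)$.} By Lemma~\ref{hyp}(ii), the real line is $C\delta_j^{-\tau}$-hyperbolic for $A^j$. The conjugate of $S[w_p]$ by $B_j$ is within $C\varepsilon'\delta_j^s$ of $A^j$, so it is uniformly hyperbolic. The energy lies in a gap.

\emph{Case 3: it stops at step $j$ with $L_0(A^j)<\pi y_*(A^j)$.} Equation~\eqref{profile} gives
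\begin{equation}\label{neg}
\Lambda_{A^j}<-\pi\delta_j/2 .
\end{equation}
We also have $y_*(A^j)\le2\delta_j$. This is clear for $j=0$. For $j\ge1$, the lines $y\ge\delta_{j-1}$ are $C\delta_j^{-\tau}$-hyperbolic for $A^{j-1}$, so they remain uniformly hyperbolic for $A^j$. Appendix~\ref{appB} proves the following.

\begin{lemma}\label{sub}
In Case 3, suppose that the energy is in the spectrum and $\rho$ is nonresonant. Then $S[w_p]$ is conjugate to the rotation by $2\pi\rho$ through a real $C^2$ map of degree zero.
\end{lemma}

\subsection{The mobility edge}

We now build one function whose sign distinguishes Cases 1 and 3. Put
\[
\Lambda_j(p)=L(S[w_p^{(j)}],2\delta_j)-4\pi\delta_j .
\]
Let $\mathcal P_j$ be the set of $p$ for which the iteration does not stop at or before step $j$.

Take $p\in\mathcal P_j$ and a complex $p'$ within $c\delta_j^\tau$ of $p$. By Eq.~\eqref{ind} and Lemma~\ref{hyp}, both $S[w_{p'}^{(j)}]$ and $S[w_{p'}^{(j+1)}]$ are uniformly hyperbolic on $\delta_j\le y\le2\delta_j$. Their slope is $2\pi$, because it is constant along the hyperbolic deformation from $A^j$. We may therefore compare their exponents on the common line $y=\delta_j$. Pluriharmonicity and Cauchy estimates give
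\begin{equation}\label{diff}
|\Lambda_{j+1}-\Lambda_j|+|\nabla(\Lambda_{j+1}-\Lambda_j)|\le C\varepsilon'\delta_j^{s-\tau}
\end{equation}
on a $c\delta_j^\tau$-neighborhood of $\mathcal P_j$. In the same way, $|\Lambda_{j+1}(p)-\Lambda_{A^j}|\le C\varepsilon'\delta_j^{s-\tau}$ for $p\in\mathcal P_j$.

Choose smooth cutoffs $0\le\chi_j\le1$ supported in these neighborhoods, with $\chi_j=1$ on $\mathcal P_j$ and $|\nabla\chi_j|\le C\delta_j^{-\tau}$. Define
\begin{equation}\label{Lambda}
\Lambda=\Lambda_0+\sum_{j\ge0}\chi_j\,(\Lambda_{j+1}-\Lambda_j).
\end{equation}
By Eq.~\eqref{diff}, the series converges in $C^1$ and $\|\Lambda-\Lambda_0\|_{C^1}\le C\varepsilon'$.

In Case 1, $\Lambda(p)=\Lambda_{A^\infty}$. In Case 3, $\Lambda(p)=\Lambda_{A^j}+O(\varepsilon'\delta_j^{s-\tau})$, which is negative by Eq.~\eqref{neg}. We have proved the following.

\begin{proposition}
Let the energy be in the spectrum.

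(a) If $\Lambda(p)\ge0$, then $S[w_p]$ is $C^k$-conjugate to a reversible $A\in\mathcal A$ with $y_*=0$ and $L_0=\Lambda(p)$.

(b) If $\Lambda(p)<0$ and $\rho$ is nonresonant, then $S[w_p]$ is $C^2$-conjugate, with degree zero, to the rotation by $2\pi\rho$.
\end{proposition}

It remains to expand $\Lambda_0$, which is analytic in $(p,t_2,t_3)$. On a hyperbolic line, the variation of the exponent is $\operatorname{Re}\int\mathcal G\,\delta w\,dx$. Here $\mathcal G$ is the diagonal Green's function, given by
\[
\mathcal G^{-1}=w-m_+-m_-,\qquad m_\pm(\theta)^{-1}=w(\theta\pm\beta)-m_\pm(\theta\pm\beta).
\]
Put $z=e^{2\pi i\theta}$. For the AA model these functions are holomorphic in $|z|\le e^{-2\pi}$, and $m_\pm=-ze^{\pm2\pi i\beta}/\lambda+O(z^2)$. Hence
\[
\mathcal G=-\frac z\lambda\left[1+\frac e\lambda z+\frac{e^2-\lambda^2+2\cos2\pi\beta}{\lambda^2}z^2+\cdots\right].
\]
The AA intercept is $\ln\lambda$, and $\delta w=-\lambda\sum_{l=2,3}t_l(z^l+z^{-l})$. We obtain, in the $C^1$ norm,
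\begin{equation}\label{exp}
\Lambda=\ln\lambda+t_2\frac e\lambda+t_3\frac{e^2-\lambda^2+2\cos2\pi\beta}{\lambda^2}+O(t_2^2+t_3^2+\varepsilon').
\end{equation}

Under either substitution for $p$, $\Lambda$ is strictly monotone in $V$ and changes sign near $V=2$. Its zero defines $V_c(E)$. The implicit function theorem gives Eq.~\eqref{ME}, and $\lambda\,\partial_\lambda\Lambda=1+O(\varepsilon)$ gives the Lyapunov exponent in part (ii).

\section{Localized and extended phases}

To identify the spectral types we need one more lemma, proved in Appendix~\ref{appC}.

\begin{lemma}\label{loc}
Let $A\in\mathcal A$ be reversible with $y_*=0$ and $L_0>0$, and let $\theta$ be nonresonant. Then every nonzero, real, polynomially bounded solution $v_n=A_n(\theta)v_0$ decays exponentially. Moreover,
\[
J=\sum_n\det\left(v_{n+1},A'(\theta+n\beta)v_n\right)\ne0 .
\]
\end{lemma}

Under a $C^1$ conjugation, the summand changes by a telescoping difference, so $J$ is unchanged. For $S[w]$ it equals $-\sum_nw'(\theta+n\beta)\psi_n^2$. Thus $J$ is proportional to the derivative of the eigenvalue with respect to the phase.

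\subsection{Nearest-neighbor hopping and nonsinusoidal potential}\label{secA}

For $H^{\rm pot}$, the region $V>V_c(E)$ is $\Lambda>0$. By Schnol's theorem, spectrally almost every energy has a polynomially bounded solution. Part (a) of the Proposition and Lemma~\ref{loc} make that solution decay exponentially for every nonresonant $\theta$. The spectrum is therefore pure point in this region.

In the region $\Lambda<0$, $dN$-almost every energy has nonresonant $\rho$, because $N=1-2\rho$. By part (b), all solutions at such energies are bounded. The spectral measure is purely absolutely continuous on this set \cite{Simon}. The remaining energies carry no spectral weight for almost every $\theta$, since $dN$ is the phase average of the spectral measures. This proves the Theorem for $H^{\rm pot}$.

We can now compare with Ref.~\cite{VD}. For the potential $V\cos\varphi\,(1+\alpha_1\cos\varphi+\alpha_2\cos^2\varphi)$, its ansatz is $V=2/[1+\alpha_1E/2+\alpha_2E^2/4]$. Expanding the potential in harmonics and using Eq.~\eqref{ME}, we find
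\begin{equation}\label{cmp}
V_c=2-\alpha_1E-\tfrac12\alpha_2E^2-2\alpha_2\cos^2\pi\beta+O(\alpha_1^2+\alpha_2^2).
\end{equation}
The $\alpha_1$ term agrees with the ansatz and with the GPD edge $V=2-\alpha E$. The term $-2\alpha_2\cos^2\pi\beta$ is absent from the ansatz. Its size shows why the omission is mild for the golden mean, where $\cos^2\pi\beta\approx0.13$.

\subsection{Long-range hopping and sinusoidal potential}

For $H^{\rm hop}$, the signs are exchanged. Let $\hat H_\theta$ denote the dual chain, to which the arguments of Sec.~\ref{secA} apply.

\emph{Localized side.} Let $I=\{E:V>V_c(E)\}$, where $\Lambda<0$. We follow the counting argument of Ref.~\cite{JK}. For $dN$-almost every $E\in I$, part (b) gives a nonzero $C^2$ function $u$ with
\[
e^{2\pi i\rho}u(\theta+\beta)+e^{-2\pi i\rho}u(\theta-\beta)=w_p(\theta)u(\theta).
\]
Its Fourier coefficients are $O(|n|^{-2})$ and form an eigenvector of $H^{\rm hop}_\rho$ with energy $E$. The conjugate function gives an eigenvector at phase $-\rho$.

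The phases $\phi=\pm\rho(E)$ obtained in this way form a set $\Omega$ of measure $N(I)$. Choose normalized eigenvectors $u^\phi$ measurably on $\Omega$. Then $H^{\rm hop}_\theta$ has the eigenvector $u^{\theta+m\beta}(\cdot-m)$ whenever $\theta+m\beta\in\Omega$. For almost every $\theta$, these have distinct energies and are orthogonal. Their averaged weight at the origin is
\[
\int_0^1\sum_{m:\,\theta+m\beta\in\Omega}|u^{\theta+m\beta}(-m)|^2\,d\theta=|\Omega|=N(I).
\]
This is the entire averaged spectral weight of $I$. By translation the same holds at every site, so these eigenvectors are complete in $I$ for almost every $\theta$.

\emph{Extended side.} Let $I=\{E:V<V_c(E)\}$, where $\hat H_\theta$ is localized. As in Ref.~\cite{GJLS}, list its normalized eigenpairs in $I$ whose leftmost maximum is at the origin. They form measurable functions $(E_b(\theta),u_{b,\theta})$ on sets $\Theta_b$, and their translates give all eigenpairs in $I$.

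By Lusin's theorem, $\Theta_b$ is exhausted up to a null set by compact sets on which the eigenpair is continuous. Let $(E,u)$ and $(E',u')$ be its values at $\theta$ and $\theta'$ in one such set. Then
\[
(E'-E)\langle u,u'\rangle=\langle u,(\hat H_{\theta'}-\hat H_\theta)u'\rangle .
\]
As $\theta$ and $\theta'$ tend to a common point, $(E'-E)/(\theta'-\theta)$ tends to a nonzero multiple of $J$. By Lemma~\ref{loc}, $E_b$ is locally bi-Lipschitz on the compact set. It therefore maps Lebesgue measure to an absolutely continuous measure.

For bounded Borel $F$, Aubry duality gives the following identity in $L^2(d\phi)$:
\[
\langle0|F(H^{\rm hop}_\phi)|0\rangle=\sum_ne^{2\pi in\phi}\int_0^1\langle n|F(\hat H_\theta)|0\rangle\,d\theta .
\]
For $F$ supported in $I$, insert the eigenfunction expansion and shift $\theta$. The right side becomes
\[
\sum_b\int_{\Theta_b}F(E_b(\theta))\,|\hat u_{b,\theta}(\phi)|^2\,d\theta ,
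\]
where $\hat u$ is the Fourier series of $u$. A countable family of $F$ determines the spectral measure, which is thus absolutely continuous on $I$ for almost every $\phi$. Translation gives the other sites. This completes the proof of the Theorem.

\begin{corollary}
Let $t_l=l^{-\gamma}$ with $\gamma\ge\gamma_0(M)$. The mobility edge of $H^{\rm hop}$ is strictly increasing and satisfies
\begin{equation}\label{power}
V_c(E)=2+2^{1-\gamma}E+2\cdot3^{-\gamma}\left(E^2-1+2\cos2\pi\beta\right)+O(4^{-\gamma}).
\end{equation}
If $|V-2|\le2^{1-\gamma}$, there is exactly one $E_c$ with $V_c(E_c)=V$. For almost every phase, the spectrum is pure point below $E_c$ and absolutely continuous above it. Both parts are nonempty, and there is no singular continuous spectrum.
\end{corollary}

\begin{proof}
We have $\varepsilon=O(2^{-\gamma})$ and $t_2^2+t_3^2+\varepsilon'=O(4^{-\gamma})$. This gives Eq.~\eqref{power} and $V_c'=2^{1-\gamma}[1+o(1)]>0$, so $|E_c|<3/2$. The critical AA density of states is symmetric with second moment $4$. Hence, for large $\gamma$, the spectrum reaches beyond $3/2$ on both sides. The single energy $E_c$ has no weight for almost every phase, since $N$ is continuous.
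\end{proof}

To first order, the long-range ansatz of Ref.~\cite{VD} is $V=2+2t_2E+2t_3(E^2-3)$. Its $t_2$ term is correct and agrees with the BD model. Its $t_3$ term must be increased by $8t_3\cos^2\pi\beta$.

\section{Conclusion}

We have shown that analyticity is not needed for a sharp mobility edge near the AA transition. For hopping or potential harmonics with fast power-law decay, the edge is the zero set of the function \eqref{Lambda}, and the spectral type is determined everywhere off that set. On the edge, the transfer matrix \eqref{S} is smoothly conjugate to a critical analytic one.

The result has three limitations. The constants $s$, $\varepsilon_0$ and $\gamma_0$ come from compactness and are not explicit, so we make no claim for $\gamma=2$ or $3$. Numerical work indicates that slow decay can change the phase diagram \cite{Gopal,Deng}. The frequency must be of bounded type, a class that includes all quadratic irrationals. Finally, we do not treat simultaneous perturbations of the hopping and the potential.

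\appendix

\section{Power-law bounds at criticality}\label{appA}

\subsection{A bounded normal form}

We write $\zeta=\xi+i\eta$ for a rescaled phase. Let $\mathcal B$ be the compact set of $\beta'$ for which $|\beta'|\in(0,1)$ is irrational with digits at most $M$. Let $\mathcal S$ consist of the real cocycles $G$, with frequency in $\mathcal B$, that are holomorphic on $|\eta|<R+2$ and have the profile \eqref{profile} with $L_0\le4$ and $y_*\le1$. By (F1), $\mathcal S$ is closed under locally uniform limits.

\begin{lemma}\label{nf}
There is $C_0$ such that every $G\in\mathcal S$ is conjugate, by a real holomorphic map on $|\eta|\le R$, to a cocycle of norm at most $C_0$ there.
\end{lemma}

\begin{proof}
\emph{Step 1: a three-term equation.} Put $z=e^{2\pi i\zeta}$. On $\eta>1$, $G$ is uniformly hyperbolic with slope $2\pi$. Its invariant line bundles are holomorphically trivial, and the expanding multiplier has the winding number of $z^{-1}$. Solving a scalar cohomological equation gives a periodic unimodular frame $B$ in which $G=\operatorname{diag}(gz^{-1},g^{-1}z)$, with $g$ constant. On $\eta<-1$, use the frame $\overline{B(\bar\zeta)}$.

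These frames extend the trivial bundle on the annulus across $z=0$ and $z=\infty$. The result is a bundle of rank two and degree zero on the Riemann sphere. By Riemann-Roch it has nonzero holomorphic sections, and by symmetry it has a real one, $\psi$. Define
\[
\psi_+=G^{-1}\psi(\cdot+\beta'),\qquad \psi_-=(G\psi)(\cdot-\beta').
\]
These have at most simple poles at $0$ and $\infty$. Hence $a=\det(\psi,\psi_-)$ and $b=\det(\psi_+,\psi_-)$ are real trigonometric polynomials of degrees at most one and two.

We claim that $a\not\equiv0$. Otherwise $\psi$ spans an invariant line field. Divide out its zeros in $|\eta|\le R$ by a real trigonometric polynomial of period two. The multiplier is then real and zero-free, so its winding number is zero. This makes $L(G,\eta)$ constant, contrary to Eq.~\eqref{profile}.

Normalize $\|a\|=1$, and put $\Psi=(\psi,\psi_-)$ and $a^+=a(\cdot+\beta')$. Cramer's rule gives $a\psi_+=b\psi-a^+\psi_-$, so
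\begin{equation}\label{Gamma}
\Psi(\cdot+\beta')^{-1}G\Psi=\frac1{a^+}\begin{pmatrix}0&-a\\a^+&b\end{pmatrix}=:\Gamma .
\end{equation}

\emph{Step 2: compactness.} It suffices to show that every sequence $G_i\in\mathcal S$ has a subsequence with bounded conjugates. We may assume $a_i\to a$.

The $b_i$ are bounded. If not, pass to a subsequence on which $b_i/\|b_i\|$ converges and $\|b_i\|\to\infty$. Choose a line that avoids the zeros of both limits. On it, one diagonal entry of $\Gamma_i$ diverges uniformly while the other entries stay bounded. Then $L(G_i,\eta)\to\infty$, which is impossible in $\mathcal S$.

Choose $R'\in(R,R+1)$ so that $a$ has no zeros on $|\eta|=R'$. On these two lines $\Gamma_i$ is bounded. Inside, $a$ and all late $a_i$ have the same number $d\le2$ of zeros per period.

\emph{Step 3: removing these zeros.} Let $\mathcal O$ be the Dedekind ring of real periodic functions holomorphic near $|\eta|\le R'$. The rows of $\Psi_i$ generate a module $\mathcal M_i\supset a_i\mathcal O^2$ of real codimension $d$ in $\mathcal O^2$.

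Let $\mathcal V$ be the six-dimensional space of rows of real trigonometric polynomials of degree at most one. It maps onto $\mathcal O^2/a_i\mathcal O^2$ and onto $\mathcal O^2/a\mathcal O^2$. Along a subsequence, $\mathcal V\cap\mathcal M_i$ converges to a subspace of codimension $d$. This subspace contains $(a,0)$ and $(0,a)$, so the module $\mathcal M$ it generates has codimension at most $d$.

The determinant of any two rows of $\mathcal M$ is divisible by $a$, since divisibility by $a_i$ passes to the limit. A module and its determinant ideal have equal codimension, so this ideal is exactly $a\mathcal O$. By Steinitz's theorem, $\mathcal M$ is free. Let the rows of $T$ be a basis, with $\det T=a$.

Approximating the generators gives matrices $T_i\to T$ with rows in $\mathcal M_i$. Thus $T_i=X_i\Psi_i$ with $X_i$ real and holomorphic. We have $\det X_i=\det T_i/a_i\to1$ on the boundary lines, and hence inside. Moreover,
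\[
X_i(\cdot+\beta')G_iX_i^{-1}=T_i(\cdot+\beta')\Gamma_iT_i^{-1}.
\]
The right side is bounded on the boundary lines. The left side is holomorphic, so it is bounded inside. Dividing $X_i$ by $\sqrt{\det X_i}$ finishes the proof.
\end{proof}

\subsection{Renormalized frames}

Let $a_n$ now denote the digits of $\beta$. Set $(q_0,\omega_0)=(0,-1)$, $(q_1,\omega_1)=(1,\beta)$, and
\[
(q_{n+1},\omega_{n+1})=a_n(q_n,\omega_n)+(q_{n-1},\omega_{n-1}).
\]
Then $\omega_n\equiv q_n\beta$ modulo $1$ and $\beta_n=\omega_{n+1}/\omega_n\in\mathcal B$. Also $q_{n+1}|\omega_n|+q_n|\omega_{n+1}|=1$ and $\frac1{M+1}\le|\beta_n|\le\frac{M+1}{M+2}$.

A frame at level $n$ is a real holomorphic unimodular $\Phi_n$ with $\Phi_n(\theta+\omega_n)=A_{q_n}(\theta)\Phi_n(\theta)$. It defines a cocycle of frequency $\beta_n$ \cite{AK},
\begin{equation}\label{G}
G^n(\theta/\omega_n)=\Phi_n(\theta+\omega_{n+1})^{-1}A_{q_{n+1}}(\theta)\Phi_n(\theta).
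\end{equation}
Its $m$th iterate is $\Phi_n(\theta')^{-1}A_r(\theta)\Phi_n(\theta)$, where $r=mq_{n+1}+\lfloor m|\beta_n|\rfloor q_n$ and $|\theta'-\theta|\le|\omega_n|$. Since $r/m\to1/|\omega_n|$,
\begin{equation}\label{scale}
L(G^n,\eta)=L(A,\omega_n\eta)/|\omega_n| .
\end{equation}

\begin{lemma}\label{frames}
Let $A\in\mathcal A$ satisfy $L_0\le4|\omega_n|$ and $y_*\le|\omega_n|$. There is a frame $\Phi_n$ on $|y|<R|\omega_n|$ with $\|G^n\|_R\le C$. In that strip,
\[
\|\Phi_n\|\le C|\omega_n|^{-\tau}\quad(|x|<R|\omega_n|),\qquad
\|A_r\|\le C|\omega_n|^{-\tau}\quad(0\le r\le q_{n+1}).
\]
\end{lemma}

\begin{proof}
We use a standard normalization (compare Ref.~\cite{AK}). If $G$ is real, holomorphic and unimodular on a strip, then $Z(\zeta+1)=G(\zeta)Z(\zeta)$ has a solution of the same kind on any narrower strip. Indeed, the vector solutions form a free module by Steinitz's theorem. For a bounded family of $G$, the solutions can be taken uniformly bounded on compact sets. By Montel's theorem this reduces to $G$ near the identity, where it is Cartan's gluing lemma.

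Start with $\Phi_0=1$. Suppose that $i\le n$ and $\|G^{i-1}\|_R\le\max(C_0+1,\sup_{\mathcal A}\|A\|_R)$. In the frame $\Phi_{i-1}$, the matrices $A_{q_i}$ and $A_{q_{i+1}}$ become $G^{i-1}$ and its $a_i$th iterate. Both are bounded on a strip of half-width at least $R+4$ in units of $|\omega_i|$.

Normalize the first of them. By Eq.~\eqref{scale}, the resulting cocycle lies in a fixed compact subset of $\mathcal S$. Each point of this subset has a conjugacy from Lemma~\ref{nf}, and the same map gives norm at most $C_0+1$ for nearby cocycles and frequencies. Finitely many maps therefore suffice.

This yields $\Phi_i$ with $\|G^i\|_R\le C_0+1$ and $\|\Phi_{i-1}^{-1}\Phi_i\|\le C$ on the box $|x|,|y|<R|\omega_i|$. Hence $\|\Phi_n\|\le C^n\le C|\omega_n|^{-\tau}$ on its box.

For the last bound, write $r=\sum_{i=1}^nr_iq_i$ with $0\le r_i\le M+1$. Start at $x=0$ and apply the factors in decreasing order of $i$. The $i$th factor is bounded in the frame $\Phi_{i-1}$. After it, the displacement is at most $(M+1)(M+2)|\omega_i|$, so the next change of frame takes place inside its box. Thus $\|A_r(iy)\|\le C^{n+1}$. Translation invariance of $\mathcal A$ gives all $x$.
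\end{proof}

\subsection{Proof of Lemma \ref{hyp}}

The lines $|y|\ge1$ were treated in Sec.~\ref{sec2}. In case (i), take $\delta\le y\le1$ and $\Delta=\max(L_0/4,y)$. In case (ii), take $y=0$ and $\Delta=\max(L_0/4,y_*)$. Let $n$ be the largest index with $|\omega_n|\ge\Delta$, so that Lemma~\ref{frames} applies.

On the zone $|y'-y|\le\delta/4$, the exponent $L(A,y')$ is affine and at least $c\Delta$. Hence $G=G^n$ is uniformly hyperbolic on the rescaled zone, with $L\ge c$. Its restrictions to the lines of that zone belong to a fixed compact family.

Fix such a line and a small $\mu\ll c$. By (F3), outside a set of measure $Ce^{-cm}$ we have
\[
\bigl|\ln\|G_l(\zeta)\|-|l|L\bigr|\le\mu|l|\quad(|l|\ge m),\qquad
\|G_{2m}(\zeta-m\beta_n)\|\ge e^{2m(L-\mu)} .
\]
Let $s_l$ and $u_l$ be the most contracted directions of $G_l$ and $G_{-l}$. They move by $O(e^{-2l(L-\mu)})$ from $l$ to $l+1$. So $s_m$ and $u_m$ are within $Ce^{-2m(L-\mu)}$ of the stable and unstable directions.

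The singular value decomposition gives
\[
\|G_{2m}(\zeta-m\beta_n)\|\le\|G_m\|\,\|G_{-m}\|\sin\angle(s_m,u_m)+Ce^{2\mu m}.
\]
For large $m$, the angle is therefore at least $ce^{-4\mu m}$. Outside the exceptional set, it follows that
\[
\|P\|\le Ce^{4\mu m},\qquad \|G_mP\|+\|G_{-m}(1-P)\|\le Ce^{-m(L-7\mu)} .
\]

The first bound gives $\int\|P\|^{2\kappa}d\xi\le C$ for some small $\kappa>0$. On the exceptional set, use $\|G_{\pm m}\|\le e^{Cm}$ and the Cauchy-Schwarz inequality. After decreasing $\kappa$, we get
\[
\int_0^1\left(\|G_mP\|^\kappa+\|G_{-m}(1-P)\|^\kappa\right)d\xi\le Ce^{-cm}
\]
on every line of the zone. The integrand is subharmonic. Averaging over a disk of radius $\delta/4$ gives the pointwise bound $C\delta^{-1}e^{-cm}$ on the central line.

Finally, every iterate of $A$ starting at $x=0$ is a product of an iterate of $G$, two frames, and at most two iterates of $A$ of length at most $q_{n+1}$. Lemma~\ref{frames} gives
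\[
\|A_rP\|+\|A_{-r}(1-P)\|\le C\delta^{-\tau}e^{-cr/q_{n+1}},\qquad q_{n+1}\le1/\delta .
\]
Translation gives all $x$, and complex conjugation gives negative $y$. \qed

\section{Reducibility below the critical line}\label{appB}

We prove Lemma~\ref{sub}. Write $A=A^j$ and $\delta=\delta_j$, so that $\delta/2<y_*\le2\delta$ and $L_0<\pi y_*$. Let $\tilde A$ be the conjugate of $S[w_p]$ by $B_j$. By Eq.~\eqref{ind} and Cauchy estimates,
\[
\|\tilde A-A\|_{C^k}\le C\varepsilon'\delta^{s-k}.
\]

Take the largest $n$ with $|\omega_n|\ge y_*$. Lemma~\ref{frames} and Cauchy estimates bound $\Phi_n$ and $A_r$, $r\le q_{n+1}$, by $C\delta^{-\tau}$ in $C^k$. Expanding the products in $\tilde A-A$ then gives
\[
\|\tilde A_r-A_r\|_{C^k}\le C\varepsilon'\delta^{s-\tau}.
\]

In the frame $\Phi_n$ and the variable $\zeta$, the pair $(\tilde A_{q_n},\tilde A_{q_{n+1}})$ is thus within $O(\varepsilon')$ of $(1,G^n)$ in $C^k[-3,3]$. Choose $Z$ on a neighborhood of $[0,1]$ by a smooth interpolation. Let it equal $1$ near $0$, and equal the first member of the pair, evaluated at $\zeta-1$, near $1$. Extend $Z$ to the real line so that $\Phi_nZ$ is a frame for $\tilde A$. This frame defines a periodic cocycle $\tilde G$ with
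\[
\|\tilde G-G^n\|_{C^k}\le C\varepsilon' .
\]

By Eq.~\eqref{scale}, $G^n$ lies in a fixed compact set of real cocycles whose exponent is constant on $|\eta|\le1/(M+1)$. By (F1) and (F2), each member of this set is either uniformly hyperbolic or conjugate to a cocycle inside the neighborhood required by (F4). Both properties are open in the frequency and in the $C^k$ norm. A finite cover shows that, for small $\varepsilon$, one of them holds for $\tilde G$. The first would place the energy in a gap, so the second holds.

Renormalization replaces $2\rho$ by $\pm2\rho/\omega_n$, and changes of frame shift it by elements of $\mathbb Z+\beta_n\mathbb Z$ \cite{AK}. Since $\omega_n(\mathbb Z+\beta_n\mathbb Z)=\mathbb Z+\beta\mathbb Z$, nonresonance is preserved. By (F4), $\tilde G$ is $C^4$-conjugate to a constant, which is elliptic by nonresonance.

Hence $\tilde G$ preserves a $C^4$ field of positive quadratic forms. Transported by the frame, this field is invariant under both generators $(q_n,\omega_n)$ and $(q_{n+1},\omega_{n+1})$. These generate the same lattice as $(q_0,\omega_0)$ and $(q_1,\omega_1)$. The field is therefore $1$-periodic in $\theta$ and invariant under $\tilde A$.

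Its positive square root conjugates $\tilde A$ to rotations with a periodic $C^4$ angle. The cohomological equation for that angle has a $C^2$ solution, because $\operatorname{dist}(m\beta,\mathbb Z)\ge c/|m|$. These conjugations and $B_j$ all have degree zero, so the final angle is $2\pi\rho$. \qed

\section{Localization and nonzero velocity}\label{appC}

We prove Lemma~\ref{loc}. Write $L=L_0$ and $L'=L+\mu$, with $\mu>0$ arbitrarily small. Constants may depend on $A$, $\theta$ and $v$. Normalize $\|v_0\|=1$.

\emph{Interpolation.} Let $f_n(\theta)$ be the upper left entry of $A_n(\theta-(n-1)\beta/2)$. It is even, by reversibility. On $y=1$ it is zero-free, comparable to the norm of that matrix, and winds like $z^{-n}$. Jensen's formula therefore gives $\max_x|f_n(x)|\ge ce^{nL}$.

By (F3) on $y=\pm1$, the harmonics of $f_n$ above $1.1n$ sum to $O(e^{n(L-1/2)})$. Up to this error, $f_n$ is a polynomial of degree at most $1.1n$ in $\cos2\pi\theta$. Take more than $1.1n+1$ nodes, with Lagrange interpolation constant $\mathcal L\le e^{n/4}$. Then
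\begin{equation}\label{big}
|f_n|\ge ce^{nL}/\mathcal L\quad\text{at some node}.
\end{equation}

To bound $\mathcal L$, factor each difference of cosines into two sines. For any real $x$ and any block of at most $n$ consecutive integers,
\[
\Bigl|{\sum_m}'\ln|2\sin\pi(x+m\beta)|\Bigr|\le C\ln^2n,
\]
where the prime omits the smallest term. This follows by splitting into $O(\ln n)$ blocks of lengths $q_i$ and using the $O(\ln q_i)$ bound of Ref.~\cite{AJ} on each.

Let $\mathcal I$ consist of $\lfloor0.56n\rfloor$ consecutive integers in $[-0.8n,-0.2n]$. Put $\theta_m=\theta+(m+(n-1)/2)\beta$, so that $f_n(\theta_m)$ is an entry of $A_n(\theta+m\beta)$. Since $\theta$ is nonresonant, we obtain two admissible sets of nodes.

(I) The nodes $\theta_m$ with $m\in\mathcal I\cup(\mathcal I\pm n)$, for either sign, have $\mathcal L\le e^{C\ln^2n}$.

(II) The nodes $\theta_m$ and $\theta_m+h$ with $m\in\mathcal I$ and $h=e^{-\kappa n}$ have $\mathcal L\le e^{C\ln^2n}/h$. Here $\kappa>0$ is small. The extra factor arises because each node has exactly one partner at distance $h$.

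\emph{Decay.} For unimodular $X$ and $Y$, Cramer's rule gives
\[
\|v\|\,\|XY\|\le C\left(\|X\|\,\|Y^{-1}v\|+\|Y\|\,\|Xv\|\right).
\]
Split a block of length $n$ at a site $l$ that is at least $0.2n$ from both ends. By (F3) and the polynomial bound on $v$,
\begin{equation}\label{split}
\|v_l\|\,\|A_n(\theta+m\beta)\|\le Cn^Ce^{0.8nL'} .
\end{equation}
With $l=0$, this shows $\|A_n(\theta+m\beta)\|\le e^{0.9nL}$ for $m\in\mathcal I$. The large node of set (I) therefore has $m\in\mathcal I\pm n$. Equation~\eqref{split} with $l=\pm n$ now gives $\|v_{\pm n}\|\le e^{-0.1nL}$.

\emph{Velocity.} Suppose that $J=0$, and take $m\in\mathcal I$. Let $\phi_l$ and $\phi'_l$ be real solutions with unit norm at the sites $m$ and $m+n$, respectively. The matrix elements of the derivative $A_n'(\theta+m\beta)$ are
\begin{equation}\label{der}
\sum_{l=m}^{m+n-1}\det\left(\phi'_{l+1},A'(\theta+l\beta)\phi_l\right).
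\end{equation}

The Wronskians of $\phi$ and $\phi'$ with $v$ are $O(e^{-cn})$, with $c$ independent of $\mu$. Decomposing at site $0$ gives
\[
\phi_l=gv_l+O(e^{-cn+L'|l|}),\qquad \phi'_l=g'v_l+O(e^{-cn+L'|l|}),
\]
where $|g|\le Ce^{L'|m|}$ and $|g'|\le Ce^{L'(m+n)}$.

For $l\ge0$, first replace $\phi$ by $gv$, using $\|\phi'_l\|\le Ce^{L'(m+n-l)}$. Then replace $\phi'$ by $g'v$. Each replacement costs $O(e^{(L'-c)n})$. For $l<0$, make the replacements in the opposite order. The sum \eqref{der} thus equals $gg'J+O(ne^{(L'-c)n})$, and its first term vanishes.

By (F3) and Cauchy estimates on a thin strip, $\|A_n''\|\le Ce^{nL'}$. Choose $2\kappa<\min(c,0.1L)$. Taylor's formula then gives $|f_n|\le Ch^2e^{nL'}$ at every node of set (II). For $\mu<\kappa/2$ and large $n$, this contradicts Eq.~\eqref{big}. Hence $J\ne0$. \qed

\end{document}
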